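# Weak coupling limits of Benjamin–Ono with rougher than white data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the periodic Benjamin–Ono equation with Gaussian data that are $\gamma\ge 1/4$ derivatives rougher than white noise, so that the second Picard iterate has infinite variance. When the coupling vanishes at a suitable rate, the renormalised solutions converge in law, globally in time, and an independent white noise appears in the initial condition of the limit. Depending on the rate, the limit solves the linear equation or the renormalised Benjamin–Ono equation itself. This follows from a general limit theorem for Gaussian data with amplitudes bounded in $\mathcal FL^{-1/2,4}$.

## 1 Introduction

This paper concerns the Benjamin–Ono equation on $\mathbb T=\mathbb R/2\pi\mathbb Z$ with a rough random initial condition:
$$\partial_tu=\partial_x(|D|u-u^2),\qquad u(0)=\zeta:=\sum_{n\neq0}|n|^\gamma g_ne_n.\tag{1.1}$$
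Here $D=-i\partial_x$, $e_n(x)=e^{inx}$, the $(g_n)_{n\ge1}$ are independent standard complex Gaussians, and $g_{-n}=\bar g_n$. The case $\gamma=0$ is white noise. The equation is globally well-posed in $H^s$ exactly when $s>-1/2$ [GKT]; see also [KLV, GéT]. This covers $\gamma<0$, including the Gibbs measure studied in [De].

Scaling points to a different threshold. The symmetry $u\mapsto\mu u(\mu^2t,\mu x)$ formally multiplies $\zeta$ by $\mu^{1/2-\gamma}$ in law, so the nonlinearity is weak on small scales whenever $\gamma<1/2$. An obstruction arises earlier, however. The frequency pairs $(n+k,-n)$ contribute
$$e^{itk^2}\sum_{n\ge1}\frac{\hat\zeta(n+k)\overline{\hat\zeta(n)}}{n}\big(1-e^{2itnk}\big)$$
to the $k$-th mode of the second Picard iterate. The variance of this sum behaves like $\sum n^{4\gamma-2}$, which diverges for $\gamma\ge1/4$. Accordingly, Tzvetkov [Tz, Section 4] predicts probabilistic well-posedness, after renormalisation, for amplitudes in the Fourier–Lebesgue space $\mathcal FL^{-1/2,4}$. The amplitudes $|n|^\gamma$ lie in this space only for $\gamma<1/4$. Our question is what happens for $\gamma\ge1/4$.

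Limits beyond such a variance blowup were obtained for the KPZ equation by Hairer [Ha], who weakens the noise, and by Gerencsér and Toninelli [GT], who weaken the nonlinearity. Other parabolic equations are treated in [GH, DG]. On the dispersive side there are results for the Benjamin–Bona–Mahony equation [LLOT] and the quadratic wave equation [LLLOT]; see also [OT]. In these two models the Duhamel operator gains a derivative, and the limiting equation needs no renormalisation. In (1.1) the nonlinearity loses a derivative, and the limit will itself lie outside the deterministic theory.

Let $\zeta^\varepsilon$ be the part of $\zeta$ with $|n|\le1/\varepsilon$. Given a coupling $\lambda_\varepsilon>0$ and a constant $C^\varepsilon$, consider
$$\partial_tu^\varepsilon=\partial_x\big(|D|u^\varepsilon-\lambda_\varepsilon(u^\varepsilon)^2+2C^\varepsilon u^\varepsilon\big),\qquad u^\varepsilon(0)=\zeta^\varepsilon.\tag{1.2}$$
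The counterterm only passes to a moving frame, and $u^\varepsilon$ is smooth and global. Put
$$\nu_\varepsilon=\Big(\sum_{1\le n\le1/\varepsilon}n^{4\gamma-2}\Big)^{-1/4}.$$
Thus $\nu_\varepsilon\asymp\varepsilon^{\gamma-1/4}$ for $\gamma>1/4$, and $\nu_\varepsilon\asymp|\log\varepsilon|^{-1/4}$ for $\gamma=1/4$.

Let $(\tilde g_n)_{n\ne0}$ be an independent copy of $g=(g_n)$, and let $\tilde g_0$ be a further independent real standard Gaussian. Set $\tilde\xi=\sum_{n\ne0}\tilde g_ne_n$, and write $\mathcal P_t=e^{t\partial_x|D|}$ for the linear flow. All limits in law below hold jointly with $g$.

**Theorem 1.1.** *Let $\gamma\ge1/4$. In each of the following cases there are deterministic constants $C^\varepsilon$ such that the stated limit holds in law in $H^{-5-\gamma}_{\rm loc}(\mathbb R\times\mathbb T)$ as $\varepsilon\to0$.*

*(i) If $\lambda_\varepsilon/\nu_\varepsilon^2\to c\in[0,\infty)$, then $u^\varepsilon\to\mathcal P_t(\zeta+c\tilde\xi)$.*

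*(ii) If $\lambda_\varepsilon/\nu_\varepsilon^2\to\infty$ and $\lambda_\varepsilon/\nu_\varepsilon\to0$, then $\nu_\varepsilon^2\lambda_\varepsilon^{-1}u^\varepsilon\to\mathcal P_t\tilde\xi$.*

*(iii) If $\lambda_\varepsilon=\nu_\varepsilon$, then $\nu_\varepsilon u^\varepsilon\to\tilde u(t,x-2\tilde g_0t)$. Here $\tilde u$ is the renormalised Benjamin–Ono solution with datum $\tilde\xi$. That is, it is the limit in probability of the solutions of (1.2) with coupling $1$, the truncation of $\tilde\xi$ as datum, and counterterm $\sum_{1\le n\le1/\varepsilon}1/n$.*

**Remark 1.2.** Case (i) is the scaling of [GT], and case (iii) is that of [Ha]. In (iii), $\nu_\varepsilon u^\varepsilon$ solves the equation with coupling $1$ and with data tending to zero in $H^{-1}$. In [LLOT, LLLOT], vanishing data turn into a random force. Here the limit is unforced and has a new initial condition, so the convergence cannot be uniform in time.

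We deduce Theorem 1.1 from a statement about general amplitudes. For a nonnegative sequence $\alpha=(\alpha_n)_{n\ge1}$, set $\alpha_{-n}=\alpha_n$, $\alpha_0=0$ and
$$\zeta_\alpha=\sum_n|n|^{1/2}\alpha_ng_ne_n.$$
The amplitudes lie in $\mathcal FL^{-1/2,4}$ exactly when $\alpha\in\ell^4$. The torus carries the normalised measure, $f^\circ=f-\int f$, and $|D|^{-1}$ annihilates constants. For real $f$ let
$$\Gamma(f)=\tfrac14\big(2f|D|f-|D|(f^2)\big),\qquad\text{so that}\qquad\widehat{\Gamma(f)}(k)=\sum_{n\ge1}n\hat f(n+k)\overline{\hat f(n)}\quad(k\ge0).$$
For finitely supported $\alpha$ define
$$X=|D|^{-1}\zeta_\alpha,\quad C_1=\mathbf E\Gamma(X),\quad Q_\alpha=\Gamma(X)-C_1,\quad Y=|D|^{-1}Q_\alpha,\quad C_2=\mathbf E\Gamma(Y).$$
Then $C_1=\sum_{n\ge1}\alpha_n^2$ and
$$\hat Q_\alpha(k)=\sum_{n\ge1}\sqrt{\tfrac n{n+k}}\,\alpha_n\alpha_{n+k}\big(g_{n+k}\bar g_n-\mathbf 1_{k=0}\big),\qquad k\ge0.\tag{1.3}$$
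This orthogonal series defines $Q_\alpha$ for every $\alpha\in\ell^4$. For finitely supported $\alpha$, let $u_\alpha$ solve (1.2) with coupling $1$, counterterm $C_1+C_2$ and datum $\zeta_\alpha$.

From now on $\varepsilon$ runs through a sequence tending to $0$. We consider finitely supported $\alpha^\varepsilon$ such that, for some $\alpha$ and some numbers $\sigma_k\ge0$,
$$\sup_\varepsilon\|\alpha^\varepsilon\|_{\ell^4}<\infty,\qquad\|\alpha^\varepsilon-\alpha\|_{\ell^\infty}\to0,\qquad\sum_{n\ge1}(\alpha^\varepsilon_n\alpha^\varepsilon_{n+k})^2\to\sum_{n\ge1}(\alpha_n\alpha_{n+k})^2+\sigma_k^2\quad(k\ge0).\tag{1.4}$$
The first two conditions imply the third along a subsequence. We will see that $\sigma_k\le\sigma_0$. Put $\eta=\sum_{k\in\mathbb Z}\sigma_{|k|}\tilde g_ke_k$. Then
$$\zeta_\alpha+\eta^\circ=\sum_n|n|^{1/2}\alpha^*_ng^*_ne_n,\qquad\alpha_n^*=(\alpha_n^2+\sigma_n^2/n)^{1/2},$$
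where $\alpha^*\in\ell^4$ and $g^*$ has the law of $g$.

**Theorem 1.3.** *The following hold, with solutions regarded as elements of $H^{-5}_{\rm loc}(\mathbb R\times\mathbb T)$.*

*(a) Under (1.4), $Q_{\alpha^\varepsilon}\to Q_\alpha+\eta$ in law in $H^{-1}(\mathbb T)$.*

*(b) The map $\alpha\mapsto u_\alpha$ extends to all nonnegative $\alpha\in\ell^4$, continuously in probability. Under (1.4), there is a deterministic $c_*\in\mathbb R$ such that*
$$u_{\alpha^\varepsilon}\to u^*\big(t,x+2(c_*-\sigma_0\tilde g_0)t\big)\quad\text{in law},$$
*where $u^*$ is the solution $u_{\alpha^*}$ built from $g^*$.*

*(c) If (1.4) holds with $\alpha=0$, and $0<\delta_\varepsilon\to0$, then*
$$\delta_\varepsilon^{-2}\big(u_{\delta_\varepsilon\alpha^\varepsilon}-\delta_\varepsilon\mathcal P_t\zeta_{\alpha^\varepsilon}\big)\to\mathcal P_t\eta^\circ\quad\text{in law}.$$

*(d) If $\sup_nn\alpha_n^2<\infty$, then $u_\alpha$ attains its datum in the following sense: for each $k\ge1$,*
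$$\frac1\tau\int_0^\infty e^{-t/\tau}\hat u_\alpha(t,k)\,dt\to\hat\zeta_\alpha(k)\quad\text{in probability as }\tau\downarrow0.$$

The integral in (d) is defined by integration by parts, since $\hat u_\alpha(\cdot,k)$ has a continuous primitive of at most linear growth. Part (d) applies to $\tilde u$, so the limit in Theorem 1.1(iii) is nonzero.

The first assertion of (b) confirms the prediction of [Tz] for Gaussian randomisation on the whole of $\mathcal FL^{-1/2,4}$, in the sense of convergence of smooth solutions as space-time distributions. At this endpoint the second counterterm $C_2$ can diverge too, for example when $\alpha_n^4=1/(n\log^2(n+1))$.

To obtain Theorem 1.1, take $\alpha_n^\varepsilon=\nu_\varepsilon n^{\gamma-1/2}\mathbf 1_{n\le1/\varepsilon}$. This sequence has $\ell^4$ norm $1$, tends to $0$ uniformly, and is monotone on its support. Hence (1.4) holds with $\alpha=0$ and all $\sigma_k=1$. With $\delta_\varepsilon=\lambda_\varepsilon/\nu_\varepsilon$ and the counterterm of $\delta_\varepsilon\alpha^\varepsilon$, we have $\lambda_\varepsilon u^\varepsilon=u_{\delta_\varepsilon\alpha^\varepsilon}$. So (c) gives (i) and (ii). Part (b) gives (iii) after a constant change of $C^\varepsilon$, because $C_2$ is finite for $\alpha_n^*=n^{-1/2}$.

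The strategy comes from [GT]. The quadratic term with exploding variance is isolated and identified by the fourth moment theorem. The small prefactor is then counted as extra regularity of the Gaussian field, which makes all remaining terms manageable for every $\gamma$. We have no fixed point problem for a remainder, so we carry out this expansion in the quadratic form of the Lax operator.

## 2 Proof of Theorem 1.3

We write $\beta_n=\alpha_n^2$, $x_n=\hat X(n)$ and $\mu_n=\mathbf E|x_n|^2=\beta_n/|n|$, with $\mu_0=0$. Set
$$\omega(k_1,\dots,k_m)=\sum_i|k_i|-\Big|\sum_ik_i\Big|,\qquad\text{so that}\qquad0\le\omega(k,l)\le2\min(|k|,|l|).$$
Wick products are denoted by $:\;:$ and $\diamond$. We refer to [Ja] for Wick's formula and hypercontractivity. In this notation,
$$Q_\alpha=\tfrac14\sum_{k,l}\omega(k,l):\!x_kx_l\!:e_{k+l}.\tag{2.1}$$

### 2.1 Proof of (a)

By (1.3), $\mathbf E\hat Q_\alpha(k)\hat Q_\alpha(l)=0$ unless $k+l=0$, and
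$$\mathbf E|\hat Q_\alpha(k)|^2=\sum_{n\ge1}\frac n{n+k}\beta_n\beta_{n+k}\le\|\alpha\|_{\ell^4}^4,\qquad k\ge0.\tag{2.2}$$
This gives tightness in $H^{-1}$. Also, $\alpha\mapsto\hat Q_\alpha(k)$ is continuous from $\ell^4$ to $L^2(\Omega)$.

The coefficient of $:\!g_kg_l\!:$ in (2.1) is at most $\alpha_k\alpha_l/2$. The connected pairings of four quadratic terms are cycles. Thus the joint cumulant of $\hat Q_\alpha(p_1),\dots,\hat Q_\alpha(p_4)$ vanishes unless $\sum p_i=0$, and in that case it is bounded by a constant times
$$\sum_{\pi\in\mathfrak S_4}\sum_{l_0\in\mathbb Z}\beta_{l_0}\beta_{l_1}\beta_{l_2}\beta_{l_3},\qquad l_i=l_{i-1}+p_{\pi(i)}.\tag{2.3}$$
By Hölder's inequality, this is $\lesssim\|\alpha\|_{\ell^\infty}^4\|\alpha\|_{\ell^4}^4$.

Choose $M_\varepsilon\to\infty$ so slowly that $\alpha^{\varepsilon,\flat}:=\alpha^\varepsilon\mathbf 1_{n\le M_\varepsilon}$ tends to $\alpha$ in $\ell^4$. Then $\alpha^{\varepsilon,\sharp}:=\alpha^\varepsilon-\alpha^{\varepsilon,\flat}$ tends to $0$ uniformly. At most $k$ terms of (1.3) involve both parts. Hence, in $L^2(\Omega)$,
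$$\hat Q_{\alpha^\varepsilon}(k)=\hat Q_\alpha(k)+\hat Q_{\alpha^{\varepsilon,\sharp}}(k)+o(1).$$
For the same reason, (1.4) gives $\sum_{n\ge1}(\alpha_n^{\varepsilon,\sharp}\alpha^{\varepsilon,\sharp}_{n+k})^2\to\sigma_k^2$. In particular $\sigma_k\le\sigma_0$, by Cauchy–Schwarz.

By (2.2), the covariances of the modes of $Q_{\alpha^{\varepsilon,\sharp}}$ converge to those of $\eta$. By (2.3), their fourth cumulants tend to $0$. The fourth moment theorem [NP] states that, in a fixed homogeneous chaos, convergent variance and vanishing fourth cumulant imply a Gaussian limit. Applied to real linear combinations of modes, it gives $Q_{\alpha^{\varepsilon,\sharp}}\to\eta$. Finally, $Q_{\alpha^{\varepsilon,\sharp}}$ is independent of $(g_n)_{|n|\le M_\varepsilon}$, so the limit is independent of $g$. ∎

### 2.2 A short recap of the Lax pair

Let $\Pi$ be the projection onto the Hardy space $L^2_+$ of functions with nonnegative frequencies. Its elements are also viewed as holomorphic functions on the unit disc. We write $H^s_+=H^s\cap L^2_+$, $\langle f|h\rangle=\int f\bar h$, $T_qh=\Pi(qh)$ and $S=T_{e_1}$. The Lax operator of a smooth real function $q$ is $L_q=D-T_q$.

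Let $v$ be the global smooth solution of $\partial_tv=\partial_x(|D|v-v^2)$ with $v(0)=q$. The solution with datum $q-c$ is $v(t,x+2ct)-c$.

We use the following facts from [Gé, Theorem 2 and Section 2]. With $B_v=i(T_{|D|v}-T_v^2)$, one has $\partial_tL_v=[B_v,L_v]$ and $B_v1=-iL_v^21$. Moreover, there are unitary operators $U=U(t)$ such that
$$U^*L_{v(t)}U=L_q,\qquad U^*1=e^{itL_q^2}1,\qquad U^*S^*U=e^{it(L_q+1)^2}S^*e^{-itL_q^2}.$$

Much as in [KLV], we use a resolvent as the unknown. Let $\kappa$ be either nonreal, or real with $L_q+\kappa\ge1$, and put $w_t=(L_{v(t)}+\kappa)^{-1}1$. Conjugating $\langle S^{*k}w_t|1\rangle$ by $U$ gives a version of Gérard's explicit formula:
$$\hat w_t(k)=\big\langle(E_tS^*)^kw_0\,\big|\,1\big\rangle,\qquad E_t=e^{it(2L_q+1)}.\tag{2.4}$$
In particular $\hat w_t(0)=\hat w_0(0)\ne0$.

Set $r_t(k)=\hat w_t(k)/\hat w_0(0)$. Let $\hat\phi_t(k)$ be the Taylor coefficients at the origin of $\phi_t=\log(w_t/\hat w_0(0))$. Since $Dw=wD\phi$,
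$$k\hat\phi_t(k)=kr_t(k)-\sum_{0<j<k}j\hat\phi_t(j)r_t(k-j).\tag{2.5}$$
Thus $\hat\phi_t(k)$ is a polynomial in $r_t(1),\dots,r_t(k)$, without constant term and with linear part $r_t(k)$.

**Lemma 2.1.** *For $k\ge1$,*
$$2k\,\hat v(t,k)=(-i\partial_t+k^2+2\kappa k)\hat\phi_t(k)+\sum_{0<j<k}j(k-j)\hat\phi_t(j)\hat\phi_t(k-j).\tag{2.6}$$
*If $\kappa$ is real, then also $|\hat\phi_t(k)|\le2-2\log\hat w_0(0)$.*

*Proof.* The Lax equation and the identity $T_vD=DT_v-T_{Dv}$ give
$$\partial_tw=(B_v+iL_v^2)w=i\big(D^2-2DT_v+2T_{D\Pi v}\big)w.$$
Insert $T_vw=(D+\kappa)w-1$ and divide by $w$ near the origin. This yields
$$2D\Pi v=-i\partial_t\phi+D^2\phi+(D\phi)^2+2\kappa D\phi,$$
which is (2.6).

For real $\kappa$, the function $w=w_t$ maximises $2\operatorname{Re}\hat h(0)-\langle(L_v+\kappa)h|h\rangle$ over $H_+^{1/2}$. Suppose that $w$ vanishes at some $z_0$ with $0<|z_0|<1$. Write $w=bh$, where $b$ is the Blaschke factor of $z_0$ with $b(0)=|z_0|$. Then $|h|=|w|$ on $\mathbb T$ and $\hat h(0)>\hat w(0)$. Also
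$$\langle Dw|w\rangle-\langle Dh|h\rangle=\int\bar b\,Db\,|h|^2\ge0,$$
because $\bar b\,Db$ is a Poisson kernel. This contradicts maximality.

So $\phi$ is holomorphic in the disc. Since $\|w\|_{L^2}\le1$, on each circle of radius less than $1$ we have
$$\int\big|\log|w|\big|=2\int\log^+|w|-\log\hat w(0)\le1-\log\hat w(0).$$
Taking Fourier coefficients of $\log|w|$ and letting the radius tend to $1$ gives the bound. ∎

### 2.3 Proof of (b)

We first describe a potential by a pair on which the solution depends continuously. Let $\psi,W$ be smooth and real with $\int\psi=0$, and define $q$ by
$$W=\tfrac12\big(|D|e^\psi+e^\psi|D|\psi\big)-qe^\psi.\tag{2.7}$$
For $W=0$ this is a form of the Miura transformation of [BK, Na]. The substitution $h\mapsto e^{\Pi\psi}h$ below is related to Tao's gauge transform [Ta], and to the exponential transforms used for Anderson models in [HL, MZ].

Put $\mathcal U(\psi,W)=v^\circ$ and $\mathfrak b(\psi,W)=\inf\operatorname{spec}L_q$. Hölder spaces $\mathcal C^\theta$ are understood as closures of the smooth functions.

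**Lemma 2.2.** *The map $(\mathcal U,\mathfrak b)$ extends continuously to real pairs $(\psi,W)\in\mathcal C^{1/5}\times H^{-1/3}$ with $\int\psi=0$, with values in $H^{-5}_{\rm loc}(\mathbb R\times\mathbb T)\times\mathbb R$.*

*Proof.* Let $f=e^{\Pi\psi}$, so that $|f|^2=e^\psi$ and $\operatorname{Re}(\bar fDf)=\frac12e^\psi|D|\psi$. Let $\Pi_m$ project onto frequencies $\ge m$. From $\frac{j+k}2=\min(j,k)+\frac{|j-k|}2$ we get, for smooth $h\in L^2_+$,
$$\operatorname{Re}(\bar hDh)=\sum_{m\ge1}|\Pi_mh|^2+\tfrac12|D|\big(|h|^2\big).$$
The sum is the local Dirichlet integral of [RS]. Since $\langle L_qfh|fh\rangle$ is real, it follows that for real $\kappa$
$$\big\langle(L_q+\kappa)fh\,\big|\,fh\big\rangle=G_\kappa(h):=\int e^\psi\sum_{m\ge1}|\Pi_mh|^2+\int(W+\kappa e^\psi)|h|^2.$$

The form $G_\kappa$ makes sense for every pair in the statement. Its first term is comparable to $\langle Dh|h\rangle$, with constants $e^{\pm\|\psi\|_\infty}$. The Sobolev product estimate gives
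$$\Big|\int W|h|^2\Big|\lesssim\|W\|_{H^{-1/3}}\|h\|^2_{H^{5/12}}.$$
Hence, for $\kappa$ large, uniformly over bounded sets of pairs, $G_\kappa$ is coercive on $H^{1/2}_+$. As an operator from $H_+^{1/2}$ to its dual, it depends smoothly on $(\psi,W)$.

Since $\Pi$ is bounded on $\mathcal C^{1/5}$, the operator $T_f$ is invertible on $L^2_+$ and depends smoothly on $\psi$. So $fh\mapsto G_0(h)$ is a closed semibounded form. Its selfadjoint operator $\mathcal L(\psi,W)$ equals $L_q$ for smooth pairs, and
$$(\mathcal L(\psi,W)+\kappa)^{-1}=T_fG_\kappa^{-1}T_f^*.\tag{2.8}$$

Now take a sequence of smooth pairs converging to $(\psi,W)$. Fix $\kappa$ large, so that $L_q+\kappa\ge1$ along the sequence. By (2.8), the resolvents converge in norm. Hence $\mathfrak b$ converges, $w_0$ converges, and $\hat w_0(0)$ has a positive limit. The groups $E_t$ converge strongly, locally uniformly in $t$.

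By (2.4) and (2.5), each $\hat\phi_t(k)$ converges locally uniformly in $t$. By Lemma 2.1 these coefficients are uniformly bounded, so (2.6) has the form $\hat v(t,k)=\partial_tO(k^{-1})+O(k^2)$. Dominated convergence in $k$ shows that $v^\circ$ converges in $H^{-5}_{\rm loc}$. ∎

We next choose the pair. To identify the limit later, we allow an additional independent noise. Let $\alpha$ and $\sigma=(\sigma_k)_{k\ge0}$ be finitely supported, and let $\eta=\sum\sigma_{|k|}\tilde g_ke_k$. Keep $X$ and $C_1$ as before, and set
$$Q=Q_\alpha+\eta,\qquad Y=|D|^{-1}Q,\qquad C_2=\mathbf E\Gamma(Y),\qquad q=\zeta_\alpha+\eta-C_1-C_2.$$
Write $u_{\alpha,\sigma}=v^\circ$ and $\mathfrak b_{\alpha,\sigma}=\inf\operatorname{spec}L_q$. Then $u_{\alpha,0}=u_\alpha$.

We take $\psi=X+Y$. With $\rho=e^X$, define
$$V=\tfrac12(|D|\rho-\zeta_\alpha\rho)+(C_1-\eta)\rho,\qquad\mathcal A=\tfrac12\big(\rho|D|Y+|D|(\rho Y)-Y|D|\rho\big),$$
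$$N=V+\mathcal A,\qquad Z=\Gamma(Y)-C_2.$$
Write $f_{xy}=f(y)-f(x)$ and $K=1/(2\sin^2\frac{x-y}2)$. In the principal value sense,
$$|D|f(x)=-\int f_{xy}K\,dy,\qquad\Gamma(f)(x)=\tfrac14\int f_{xy}^2K\,dy,\qquad\mathcal A(x)=-\int\tfrac{\rho(x)+\rho(y)}2Y_{xy}K\,dy.$$
The first formula gives $e^{-Y}|D|(\rho e^Y)=|D|\rho-\int\rho(y)(e^{Y_{xy}}-1)K\,dy$. Inserting this in (2.7), we find
$$W=e^Y(N-\rho Z-\mathcal R),\tag{2.9}$$
where
$$\mathcal R(x)=\tfrac14\int\rho_{xy}Y_{xy}^2K\,dy+\tfrac12\int\rho(y)\big(e^{Y_{xy}}-1-Y_{xy}-\tfrac12Y_{xy}^2\big)K\,dy.$$

For $X\in\mathcal C^{1/5}$ and $Y\in\mathcal C^{9/20}$, both integrands are $O(|x-y|^{-9/10})$. So $\mathcal R$ is a continuous $L^\infty$-valued function of $(X,Y)$. Multiplication $\mathcal C^\theta\times H^s\to H^s$ is continuous for $|s|<\theta$. Therefore $(\psi,W)$, and with it $(u_{\alpha,\sigma},\mathfrak b_{\alpha,\sigma})$, is a fixed continuous function of
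$$(X,Y,N,Z)\in\mathcal C^{1/5}\times\mathcal C^{9/20}\times H^{-1/3}\times H^{-1/10}.\tag{2.10}$$

The main point of the next lemma is a cancellation. Each of $V$ and $\mathcal A$ can be as rough as white noise, but their sum is a quarter of a derivative smoother.

**Lemma 2.3.** *Fix $\Lambda_0<\infty$ and $\theta\in(0,1/4)$. Suppose that $\|\alpha\|_{\ell^4}\le\Lambda\le\Lambda_0$ and $\|\sigma\|_{\ell^\infty}\le\Lambda^2$. Then, in $L^2(\Omega)$,*
$$\|X\|_{\mathcal C^{1/4-\theta}}\lesssim\Lambda,\quad\|Y\|_{\mathcal C^{1/2-\theta}}\lesssim\Lambda^2,\quad\|N+\hat Q(0)\|_{H^{-1/4-\theta}}\lesssim\Lambda^3,\quad\|Z\|_{H^{-\theta}}\lesssim\Lambda^4.$$

*Proof.* We have $\|\beta\|_{\ell^2}\lesssim\Lambda^2$ and $\mathbf E|\hat Q(n)|^2\lesssim\Lambda^4$. Hence $\mathbf EX_{xy}^2\lesssim\Lambda^2|x-y|^{1/2}$, by Cauchy–Schwarz, and $\mathbf EY_{xy}^2\lesssim\Lambda^4|x-y|$. Hypercontractivity and Kolmogorov's criterion give the first two bounds.

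*The term $Z$.* For $k,M\ge0$ let $c_n=\mathbf 1_{n>M}/(n+k)$. We claim that
$$\operatorname{Var}\Big(\sum_nc_n\hat Q(n+k)\hat Q(-n)\Big)\lesssim\Lambda^8\|c\|_{\ell^2}^2\lesssim\frac{\Lambda^8}{1+M+k}.\tag{2.11}$$
For $M=0$ the left side is $\mathbf E|\hat Z(k)|^2$, so the claim implies the bound on $Z$.

Expand the variance as a sum over $n,m$. Products of covariances contribute only when $n=m$, and they give $O(\Lambda^8\|c\|_{\ell^2}^2)$. The fourth cumulants of $Q$ are those of $Q_\alpha$, and the relevant momenta are $n+k,-n,-m-k,m$.

In any cyclic order, one of the first two momenta is directly followed by one of the last two. So we can relabel each cycle in (2.3) in such a way that $l_2-l_1$ determines $n$ and $l_3-l_2$ determines $m$. The map $(l_0,n,m)\mapsto(l_1,l_2,l_3)$ is then injective. By Cauchy–Schwarz,
$$\sum_{l_0,n,m}(c_nc_m\beta_{l_0})(\beta_{l_1}\beta_{l_2}\beta_{l_3})\le\|c\|_{\ell^2}^2\|\beta\|_{\ell^2}^4.$$
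This proves (2.11).

*The term $V$.* Put $s=1/4+\theta$. For $\mathbf k\in\mathbb Z^m$ write $[\mathbf k]=\sum k_i$ and $x_{\mathbf k}=\prod x_{k_i}$. Then
$$\rho=(\mathbf E\rho)\sum_{m\ge0}\frac1{m!}\sum_{\mathbf k\in\mathbb Z^m}:\!x_{\mathbf k}\!:e_{[\mathbf k]},\qquad\mathbf E\rho=e^{\frac12\sum\mu_k}=1+O(\Lambda^2).\tag{2.12}$$
We have $\zeta_\alpha\rho=\zeta_\alpha\diamond\rho+2C_1\rho$ and $\rho\eta=\rho\diamond\eta$. Using (2.1) and symmetrising, we obtain $V=V'-\rho\diamond Q$, where
$$V'=\frac{\mathbf E\rho}2\sum_{m\ge3}\frac1{m!}\sum_{\mathbf k\in\mathbb Z^m}\Big(\sum_{i<j}\omega(k_i,k_j)-\omega(\mathbf k)\Big):\!x_{\mathbf k}\!:e_{[\mathbf k]}.$$

Order the frequencies so that $|k_1|\ge|k_2|\ge\cdots$. Then $|\omega(\mathbf k)-\omega(k_1,k_2)|\le2m|k_3|$, and every other $\omega(k_i,k_j)$ is at most $2|k_3|$. The bracket is therefore $O(m^2|k_3|)$. Also $k_3^2\mu_{k_1}\mu_{k_2}\mu_{k_3}\le\beta_{k_1}\beta_{k_2}\beta_{k_3}/|k_1|$. Hence the $m$-th chaos component satisfies
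$$\mathbf E\|V_m'\|_{H^{-s}}^2\lesssim\frac{m^7}{m!}\Big(\sum_k\mu_k\Big)^{m-3}\sup_p\sum_{|k_1|\ge|k_2|\ge|k_3|}\frac{\beta_{k_1}\beta_{k_2}\beta_{k_3}}{|k_1|}\langle k_1+k_2+k_3+p\rangle^{-2s}.$$

Consider the block $M\le|k_1|<2M$. The triple convolution of $\beta\mathbf 1_{|k|<2M}$ is $O(\Lambda^6M^{1/2})$, and it is supported on $O(M)$ integers. So the block contributes $O(\Lambda^6M^{-1}M^{1/2}M^{1-2s})=O(\Lambda^6M^{-2\theta})$.

Summing over dyadic $M$ and over $m$ gives $\mathbf E\|V'\|^2_{H^{-s}}\lesssim\Lambda^6$. The same estimate shows that the terms with large $m$ or large $\max|k_i|$ are small, uniformly in $\alpha$.

*The term $\mathcal A$.* In Fourier variables,
$$\mathcal A=\sum_{p,n}a(p,n)\hat\rho(p)\hat Y(n)e_{p+n},\qquad0\le a(p,n):=|n|-\tfrac12\omega(p,n)\le\min(|n|,|p+n|).\tag{2.13}$$
Wick's formula gives
$$\hat\rho(p):\!x_kx_l\!:\;=\hat\rho(p)\diamond:\!x_kx_l\!:+\,\mu_k\hat\rho(p+k)\diamond x_l+\mu_l\hat\rho(p+l)\diamond x_k+\mu_k\mu_l\hat\rho(p+k+l).$$
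In the uncontracted part of $\mathcal A$, the summand $|n|$ of $a(p,n)$ produces $\rho\diamond(Q-\hat Q(0))$. Its first part cancels the term $-\rho\diamond Q$ of $V$. We are left with
$$\begin{aligned}N+\hat Q(0)={}&V'-(\rho-1)\diamond\hat Q(0)-\tfrac12\sum_{p,n}\omega(p,n)\,\hat\rho(p)\diamond\hat Y(n)\,e_{p+n}\\&+\sum_{p,l}F_1(p,l)\,\hat\rho(p)\diamond x_l\,e_{p+l}+\sum_pF_2(p)\hat\rho(p)e_p.\end{aligned}\tag{2.14}$$
Here, with $n=k+l\ne0$,
$$F_1(p,l)=\tfrac12\sum_k\mu_k\omega(k,l)\frac{a(p-k,n)}{|n|},\qquad F_2(p)=\tfrac14\sum_{k,l}\mu_k\mu_l\omega(k,l)\frac{a(p-n,n)}{|n|}.$$
By (2.13), Cauchy–Schwarz and the bound $\mu_k\mu_l\omega(k,l)\le4\beta_k\beta_l/|n|$,
$$F_1(p,l)\le\sum_k\beta_k\min\Big(1,\frac{|l|}{|k|}\Big)\lesssim\Lambda^2|l|^{1/2},\qquad F_2(p)\lesssim\Lambda^4\sum_{n\ne0}\frac{\min(|n|,|p|)}{n^2}\lesssim\Lambda^4\log(2+|p|).$$

Let the variables $\Theta_n$ belong to a homogeneous chaos of order $d\le2$. In each chaos, the kernels of $\hat\rho(p)$ for different $p$ are orthogonal. Wick multiplication of chaoses of orders $m$ and $d$ costs at most $\binom{m+d}d\le(1+m)^2$ in the second moment. Hence, for deterministic $F$,
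$$\mathbf E\Big|\sum_{p+n=k}F(p,n)\,\hat\rho(p)\diamond\Theta_n\Big|^2\lesssim\sum_{p+n=k}|F(p,n)|^2\,\Sigma(p)\,\mathbf E|\Theta_n|^2,\qquad\Sigma=\sum_{m\ge0}\frac{(1+m)^2}{m!}\mu^{*m}.\tag{2.15}$$
Since $4s>1$, we have $\sum\mu_k|k|^{1-2s}\lesssim\Lambda^2$. Therefore $\sum\Sigma(p)\lesssim1$ and, by subadditivity of $|\cdot|^{1-2s}$, also $\sum\Sigma(p)|p|^{1-2s}\lesssim\Lambda^2$.

We now bound the second moments in $H^{-s}$ of the last four terms of (2.14). The first is $O(\Lambda^6)$, by (2.12) and the argument for (2.15). The second is at most a constant times
$$\Lambda^4\sum_p\Sigma(p)\sum_{n\ne0}\min\Big(1,\frac{p^2}{n^2}\Big)\langle p+n\rangle^{-2s}\lesssim\Lambda^4\sum_p\Sigma(p)|p|^{1-2s}\lesssim\Lambda^6.$$
The third is $\lesssim\Lambda^4\sum_p\Sigma(p)\sum_l\beta_l\langle p+l\rangle^{-2s}\lesssim\Lambda^6$. The fourth is $\lesssim\Lambda^8\,\mathbf E\|\rho\|_{L^2}^2$. ∎

**Proposition 2.4.** *Let $(\alpha^\varepsilon,\sigma^\varepsilon)$ be finitely supported and bounded in $\ell^4\times\ell^\infty$, and let $\alpha^\varepsilon$ converge pointwise. If the variables $g_n,\hat Q^\varepsilon(n)$ converge jointly in law, then $(g,u_{\alpha^\varepsilon,\sigma^\varepsilon},\mathfrak b_{\alpha^\varepsilon,\sigma^\varepsilon})$ converges in law. If every $\hat Q^\varepsilon(n)$ converges in probability, then so does this triple.*

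*Proof.* By Lemma 2.3, $(X,Y,N,Z)$ is tight in the space (2.10). It therefore suffices to prove joint convergence of its Fourier coefficients.

Call a sequence of random variables *elementary* if it is a polynomial of fixed degree in a fixed finite set of the variables $g_n,\hat Q^\varepsilon(n)$, with convergent coefficients. Elementary sequences converge jointly in the required sense. So do sequences that they approximate in $L^1(\Omega)$ uniformly in $\varepsilon$. We check that every mode has such approximations.

The modes of $X$ and $Y$ are elementary. For $Z$ we use (2.11); the constants $\mathbf E|\hat Q^\varepsilon(n)|^2$ converge by uniform integrability.

It remains to treat $N=V'+\mathcal A-\rho\diamond Q$. We have $\sum_{|k|>M}\mu_k\lesssim M^{-1/2}$, so $\mathbf E\rho$ converges. For $V'$ we use the uniform tail bound from the previous proof.

Let $\rho_M$ consist of the terms of (2.12) with $m\le M$ and $\max|k_i|\le M$. By (2.13), the bilinear expression $\mathcal A$ satisfies $|\hat{\mathcal A}(k)|\le|k|\,\|\rho\|_{L^2}\|Y\|_{L^2}$. So we may replace $\rho$ by $\rho_M$ and $Y$ by a Fourier truncation, at a uniformly small cost. The result is elementary.

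The argument for (2.15) likewise lets us replace $\rho$ by $\rho_M$ in each mode of $\rho\diamond Q$. For fixed $n$, only finitely many terms of $\hat Q(n)$ contain some $g_l$ with $|l|\le M$, and their coefficients converge. The rest of $\hat Q(n)$ is independent of $\rho_M$, so its Wick product with $\rho_M$ is the ordinary product. Thus the modes of $\rho_M\diamond Q$ are elementary. ∎

We can now finish the proof of (b). Two sequences with the same limiting $\alpha$ and the same limit of $(g,Q^\varepsilon)$ can be interlaced. So the limit in Proposition 2.4 depends only on these data.

If $\alpha^\varepsilon\to\alpha$ in $\ell^4$, then the modes of $Q_{\alpha^\varepsilon}$ converge in $L^2(\Omega)$. Hence $u_{\alpha^\varepsilon}$ converges in probability, to a limit that does not depend on the sequence. This gives the continuous extension.

Now assume (1.4), and let a superscript $M$ denote truncation to indices at most $M$. By (a), the sequences $(\alpha^\varepsilon,0)$ and $(\alpha^M,\sigma^M)$ both produce the limit $(g,Q_\alpha+\eta)$. So $u_{\alpha^\varepsilon}$ and $u_{\alpha^M,\sigma^M}$ have the same limit in law, jointly with $g$.

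Let $q_M^*,u_M^*,\mathfrak b_M^*$ be the objects associated with $((\alpha^*)^M,0)$ and $g^*$. The potential of $(\alpha^M,\sigma^M)$ equals $q_M^*+\sigma_0\tilde g_0-c_M$ for some deterministic $c_M$. Therefore
$$u_{\alpha^M,\sigma^M}(t,x)=u_M^*\big(t,x+2(c_M-\sigma_0\tilde g_0)t\big),\qquad\mathfrak b_{\alpha^M,\sigma^M}=\mathfrak b_M^*+c_M-\sigma_0\tilde g_0.$$
By Proposition 2.4, both $\mathfrak b_{\alpha^M,\sigma^M}$ and $\mathfrak b_M^*$ converge in probability. So $c_M$ has a finite limit $c_*$. Since $u_M^*\to u^*$ in probability, (b) follows. ∎

### 2.4 Proof of (c)

We linearise $\mathcal U$ at the origin. Let $(\psi,W)$ be a smooth pair with $\vartheta=\|\psi\|_{\mathcal C^{1/5}}+\|W\|_{H^{-1/3}}$ small. We claim that
$$\mathcal U(\psi,W)=\mathcal P_t\big(|D|\psi-W^\circ\big)+O(\vartheta^2)\quad\text{in }H^{-5}_{\rm loc}.\tag{2.16}$$

Take $\kappa=2$, and restrict $t$ to a bounded interval. Let $R=(L_q+2)^{-1}$ and $R_0=(D+2)^{-1}$. By (2.8), $\|R-R_0\|\lesssim\vartheta$. Expand (2.8) to first order, using $T_f^*1=1$ and $\Pi_m1=0$ for $m\ge1$. In $L^2$,
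$$2w_0=1+\Pi\psi-R_0\Pi(W+2\psi)+O(\vartheta^2).$$
In particular $\|S^*w_0\|_{L^2}\lesssim\vartheta$, and for $k\ge1$
$$r_0(k)=\frac{k\hat\psi(k)-\hat W(k)}{k+2}+O(\vartheta^2).$$

For $y\ge-1$ and $j\ge0$ we have
$$|e^{-2ity}-e^{-2itj}|\lesssim(j+2)^2\Big|\frac1{y+2}-\frac1{j+2}\Big|.$$
The spectral theorem then gives
$$\|E_t^*e_j-e^{-it(2j+1)}e_j\|_{L^2}\lesssim(j+2)^2\|(R-R_0)e_j\|_{L^2}\lesssim(j+2)^2\vartheta.$$
Iterating, $E_t^*(SE_t^*)^{k-1}1=e^{-itk^2}e_{k-1}+O(k^3\vartheta)$. Pairing with $S^*w_0$ in (2.4) yields
$$|r_t(k)|\lesssim\vartheta,\qquad r_t(k)=e^{itk^2}r_0(k)+O(k^3\vartheta^2).$$

Inserting the bound $|\hat\phi_t(j)|\lesssim1$ of Lemma 2.1 into (2.5) gives $|\hat\phi_t(k)|\lesssim k\vartheta$. A second insertion gives $\hat\phi_t(k)=r_t(k)+O(k^2\vartheta^2)$. Now (2.6) becomes
$$\hat v(t,k)=e^{itk^2}\big(k\hat\psi(k)-\hat W(k)\big)+\partial_tO(k^2\vartheta^2)+O(k^4\vartheta^2),$$
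which proves (2.16).

Let $X,Y,Q$ be the objects of $(\alpha^\varepsilon,0)$, and write $\delta=\delta_\varepsilon$. The pair associated with $\delta\alpha^\varepsilon$ has $\psi=\delta X+\delta^2Y$. By (2.9) and Lemma 2.3, it also has $W=-\delta^2\hat Q(0)+O(\delta^3)$ in $H^{-1/3}$, with all errors understood in probability.

Since $\alpha=0$, tightness implies that $X\to0$ in $\mathcal C^{1/5}$ in probability. Thus $\vartheta=o(\delta)$, and (2.16) gives
$$u_{\delta\alpha^\varepsilon}=\mathcal P_t\big(\delta\zeta_{\alpha^\varepsilon}+\delta^2Q^\circ\big)+o(\delta^2).$$
Part (a) completes the proof. ∎

### 2.5 Proof of (d)

Let $\mathcal L$ be the limit of the Lax operators of the truncations $\alpha^M$. For nonzero $\kappa\in i\mathbb R$ put $R=(\mathcal L+\kappa)^{-1}$. By norm resolvent convergence, (2.4)–(2.6) remain true for $\mathcal L$ and $u_\alpha$, with $\hat\phi_t(k)$ bounded and continuous in $t$. This gives the primitive mentioned after Theorem 1.3.

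As $|\kappa|\to\infty$, we have $\kappa w_0\to1$ in $L^2$. By (2.4) and (2.5), $\sup_t|\hat\phi_t(j)|\to0$ for every $j\ge1$. Choose $\kappa=i/(2k\tau)$. Then (2.6) reads
$$\hat u_\alpha(t,k)=\frac1{2ik}\Big(\partial_t-\frac1\tau\Big)\hat\phi_t(k)+o(1),$$
uniformly in $t$. So the average in (d) equals $\kappa\hat\phi_0(k)+o(1)$. By (2.5), it suffices to prove that for every $k\ge1$
$$F_\kappa:=\kappa^2\langle R1|e_k\rangle\to\hat\zeta_\alpha(k)\quad\text{in probability}.\tag{2.17}$$

We estimate the difference for truncated data, uniformly in $M$; Fatou's lemma then gives (2.17). Translation invariance gives $\mathbf EF_\kappa=0$. The derivative of $F_\kappa-\hat\zeta_\alpha(k)$ with respect to $\hat\zeta_\alpha(n)$ is $\int e_nH$, where
$$H=(\kappa R1)\,\overline{(\kappa R)^*e_k}-\bar e_k.$$
The amplitudes $|n|^{1/2}\alpha_n$ are bounded. So the Gaussian Poincaré inequality and Parseval's identity give
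$$\mathbf E|F_\kappa-\hat\zeta_\alpha(k)|^2\lesssim\mathbf E\|H\|_{L^2}^2.$$

To bound $H$, represent the operator by the simpler pair $(\psi,W)=(X,V+C_2\rho)$. Under the present assumption, $\|X\|_{\mathcal C^{2/5}}$ has uniform Gaussian tails. By (2.2), $\mathbf E|\hat Q(n)|^2\lesssim\langle n\rangle^{-1}$, so $C_2$ is bounded.

By the estimate on $V'$ and (2.15), the $m$-th chaos component of $V=V'-\rho\diamond Q$ has norm at most $C^m/\sqrt{m!}$ in $L^2(\Omega;H^{-1/3})$. Hypercontractivity then bounds all moments of $\|W\|_{H^{-1/3}}$.

The proof of Lemma 2.2 shows that $T_f$ is an isomorphism from $H_+^\theta$ onto the domain of $\langle\mathcal L\rangle^\theta$ for $\theta=0$ and $\theta=1/2$. By interpolation, this holds for all $\theta\in[0,1/2]$. For $\theta\le3/8$, $T_f$ is also an automorphism of $H^\theta_+$, because $f^{\pm1}\in\mathcal C^{2/5}$. Hence
$$\mathcal M^{-1}\|h\|_{H^\theta}\le\|\langle\mathcal L\rangle^\theta h\|_{L^2}\le\mathcal M\|h\|_{H^\theta},\qquad0\le\theta\le3/8.$$
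Here $\mathcal M$ is polynomial in $\exp\|X\|_{\mathcal C^{2/5}}$ and $\|W\|_{H^{-1/3}}$, so all its moments are bounded.

For real $y$ we have $|y/(y+\kappa)|\le|y/\kappa|^{1/8}$. Therefore
$$\|(\kappa R-1)e_j\|_{L^4}\lesssim\|(\kappa R-1)e_j\|_{H^{1/4}}\le\mathcal M^2|\kappa|^{-1/8}\langle j\rangle^{3/8},$$
and the same holds for the adjoint. So $\mathbf E\|H\|_{L^2}^2\lesssim_k|\kappa|^{-1/4}$ for $|\kappa|\ge1$, which proves (2.17). ∎

**Remark 2.5.** The proof of (d) uses bounded amplitudes, and we do not establish an initial trace for every $\alpha\in\ell^4$. Couplings $\lambda_\varepsilon\gg\nu_\varepsilon$ are also outside the scope of Theorem 1.1: the amplitudes are then unbounded in $\ell^4$, and the variance (2.2) of the generated noise diverges.
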